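\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Projective branched covers of symplectic $4$-manifolds]
{Simply connected symplectic $4$-manifolds have projective branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed simply connected symplectic $4$-manifold has, after blowing up, a cyclic symplectic branched cover which is deformation equivalent to a complex projective surface.
The cover is branched along two fibers of a Lefschetz fibration with a $(-1)$-section, and the induced fibration is holomorphic.
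The proof rests on a partial converse to the slope inequality: in large genus, a Lefschetz fibration with irreducible fibers and slope near $6$ becomes holomorphic after fiber sums with copies of itself.
\end{abstract}

\maketitle

\section{Introduction}
By the work of Donaldson \cite{Do} and Gompf \cite{G2}, Lefschetz pencils play the same role for symplectic $4$-manifolds as pencils of curves do for projective surfaces.
Many examples show that the symplectic class is the larger one, and one may ask whether the difference survives the passage to a branched cover.
We prove that in the simply connected case it does not.

\begin{thm}\label{thmA}
Let $X$ be a closed simply connected symplectic $4$-manifold.
After blowing up $X$ and deforming the symplectic form, we obtain a symplectic manifold $\widetilde X$ and a compatible Lefschetz fibration $f:\widetilde X\to S^2$ with a $(-1)$-section which has the following property.
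For infinitely many $N$, the fibration induced on the $N$-fold cyclic cover $Y_N\to\widetilde X$ branched along two regular fibers is holomorphic.
In particular, the symplectic manifold $Y_N$ is deformation equivalent to a smooth complex projective surface.
\end{thm}

\begin{thm}\label{thmB}
Let $g$ be sufficiently large, and let $f$ be a genus-$g$ Lefschetz fibration over $S^2$ without reducible fibers whose slope satisfies $|\lambda_f-6|\leq 1/8$.
\begin{enumerate}
\item[(a)] If the monodromy of $f$ is surjective, then the untwisted fiber sum of $N$ copies of $f$ is holomorphic for infinitely many $N$.
\item[(b)] Whatever the monodromy, some fiber sum of copies of $f$ is holomorphic.
\end{enumerate}
\end{thm}

We call a Lefschetz fibration holomorphic if it is isomorphic to a holomorphic one.
The two theorems are linked by the fact that $Y_N$ is the untwisted fiber sum of $N$ copies of $\widetilde X$.
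The remainder of this section describes their background.

\subsection{Non-K\"ahler symplectic $4$-manifolds}
Gompf \cite{G1} constructed simply connected symplectic $4$-manifolds with no K\"ahler structure, and realized every finitely presented group as the fundamental group of a symplectic $4$-manifold.
Auroux \cite{A0} proved that every closed symplectic $4$-manifold is a branched cover of $\CP^2$.
In Theorem~\ref{thmA} the projective surface lies above the symplectic manifold instead.

Some hypothesis on the fundamental group is needed, because $\pi_1(Y_N)\cong\pi_1(X)$.
For instance, the fibrations with fundamental group $\Z\oplus\Z_n$ found by Ozbagci and Stipsicz \cite{OS}, and by Hamada, Kobayashi and Monden \cite{HKM} with $(-1)$-sections, have no holomorphic cover of this kind.
If the gluings may be twisted, the hypothesis disappears.

\begin{cor}\label{corC}
Let $X$ be any closed symplectic $4$-manifold.
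Then there is a blow-up $\widetilde X$ of $X$ such that a fiber sum of finitely many copies of $\widetilde X$ is deformation equivalent to a smooth complex projective surface.
\end{cor}

\subsection{The slope inequality and stabilization}
Xiao \cite{Xi} proved that a holomorphic fibration of genus $g\geq2$ has slope $\lambda_f\geq 4-4/g$.
Lefschetz fibrations violating this inequality were found by Monden \cite{Mo}.
They can be simply connected and have a $(-1)$-section \cite{HKM}, and their slopes can be arbitrarily close to $2$ \cite{CK}.
A fiber sum of copies of $f$ has the same slope as $f$, so none of these examples satisfies the conclusion of Theorem~\ref{thmB}.
That theorem gives a range of slopes in which nothing else obstructs it.

The closest earlier results concern stabilization.
Building on the work of Siebert and Tian \cite{ST}, Auroux \cite{A1} showed that a genus-$2$ fibration becomes holomorphic after fiber sums with a fixed holomorphic one.
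The same holds for hyperelliptic fibrations (see \cite{KK} and \cite{AS}).
In arbitrary genus, Auroux \cite{A2} and Endo, Hasegawa, Kamada and Tanaka \cite{EHKT} classified Lefschetz fibrations up to fiber sums with a universal one.
All of these results add an auxiliary fibration.
Theorem~\ref{thmB} adds none, which is why it produces a branched cover of the original manifold.

\subsection{Pencils with surjective monodromy}
The slope of a pencil tends to $6$ as its degree grows.
To deduce Theorem~\ref{thmA} from Theorem~\ref{thmB}, we therefore need a pencil of large degree with surjective monodromy.
For linear systems on algebraic surfaces, the monodromy has been studied by Cr\'etois and Lang \cite{CL} in the toric case, and by Banerjee and Salter \cite{BS} in the simply connected case.
We construct the symplectic pencil that we need by a variant of the degree doubling of Smith \cite{Sm} and Auroux and Katzarkov \cite{AK}.
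Its monodromy is found by enlarging a subsurface one band at a time, as with the assemblages of Calderon and Salter \cite{CS}.

\begin{rem}
Our proofs give no bound for $N$, and we do not claim that the interval in Theorem~\ref{thmB} is optimal.
\end{rem}

\section{Preliminaries}
\subsection{Notations}
Surfaces are compact and oriented.
The mapping class group of a surface $R$, with the boundary fixed pointwise, is denoted by $\Gamma(R)$.
We write $\Gamma_g$ when $R$ is closed of genus $g$.
The right-handed Dehn twist along $c$ is $t_c$, and $\nu(c)$ is a regular neighborhood of $c$.

A system of disjoint properly embedded arcs in a connected surface $R$ is \textit{nonseparating} if its complement is connected.
The classification of surfaces gives the following two facts.
\begin{enumerate}
\item[(C1)] Two nonseparating systems joining the same pairs of boundary points differ by an element of $\Gamma(R)$.
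\item[(C2)] If $R$ has genus at least $k$, then any $k$ disjoint pairs of boundary points are joined by a nonseparating system.
\end{enumerate}

\subsection{Enlarging a subsurface}
Fix a surface $\Sigma$ and a subgroup $G$ of $\Gamma(\Sigma)$.

\begin{defn}
A connected subsurface $R\subset\Sigma$ of genus at least $2$ is \textit{full} if $G$ contains the image of $\Gamma(R)$.
\end{defn}

A full subsurface remains full when a boundary component is capped with a disk.

\begin{lem}\label{band}
Let $R$ be full, and let $c$ be a simple closed curve with $t_c\in G$ which meets $R$ in a single nonseparating arc.
Then $R\cup\nu(c)$ is full.
\end{lem}
\begin{proof}
The surface $R'=R\cup\nu(c)$ is obtained from $R$ by attaching a band.
Let $\kappa$ be its cocore.
The group $\Gamma(R')$ is generated by the twists along the Humphries curves and along one further curve for each additional boundary component (\cite[Corollary 4.16]{FM}, \cite{LP}).
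The further curves are copies of the first curve of the Humphries chain, separated from one another by boundary components.

We can place this system so that $\kappa$ meets only one of its curves, say $c'$, and meets it once.
If $\kappa$ joins two different boundary components, we take for $c'$ one of the copies just mentioned.
Otherwise $R'$ has genus at least $3$, and we take the last curve of the chain.
All the other curves lie in $R$.
One of them meets $c'$ exactly once, so the arc $c'\cap R$ is nonseparating.
By (C1), an element of $\Gamma(R)$ takes $c$ to $c'$.
Hence $t_{c'}\in G$.
\end{proof}

\begin{lem}\label{join}
Let $R$ and $R'$ be disjoint full subsurfaces.
Suppose that $t_c\in G$ and that $c$ meets each of them in a single nonseparating arc.
Then $R\cup\nu(c)\cup R'$ is full.
\end{lem}
\begin{proof}
Choose curves $u,u'\subset R'$ such that $u$ meets $c$ once, and $u'$ meets $u$ once and misses $c$.
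Apply Lemma~\ref{band} to $c$, $u$ and $u'$ in turn.
The resulting full subsurface meets $R'$ in a connected surface of genus one, from which $R'$ is obtained by attaching bands and disks.
Since the genus is positive, the core of each band can be closed up inside $R'$ by a nonseparating arc.
Thus Lemma~\ref{band} applies to each band.
\end{proof}

\section{Lefschetz fibrations}
\subsection{Basics on Lefschetz fibrations}
Our Lefschetz fibrations have base $S^2$, are relatively minimal, and have at most one critical point in each fiber.
A \textit{positive relator} is a word $P=t_{v_1}\cdots t_{v_n}$ equal to $1$ in $\Gamma_g$.
It determines a genus-$g$ fibration $f_P:X_P\to S^2$ with vanishing cycles $v_i$.
We write $P\sim Q$ if $P$ and $Q$ are related by elementary transformations $t_at_b\leftrightarrow t_{t_a(b)}t_a$.
In that case $f_P$ and $f_Q$ are isomorphic \cite{Kas,Ma}.

We call $P$ \textit{irreducible} if it is nonempty and all the $v_i$ are nonseparating.
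We call it \textit{surjective} if the $t_{v_i}$ generate $\Gamma_g$.
For $\psi\in\Gamma_g$, the word $P^\psi$ is obtained by replacing each $v_i$ with $\psi(v_i)$.

The fiber sums of $f_P$ and $f_Q$ have relators $PQ^\psi$.
The pull-back of $f_P$ by the $N$-fold cyclic cover of $S^2$ branched at two regular values has relator $P^N$.
In particular, if $f_P$ is holomorphic, then so is $f_{P^N}$.
If $f_P$ has a section, then $\pi_1(X_P)$ is the quotient of the fundamental group of the fiber by the normal closure of the $v_i$.

Let $n(P)$ be the length of $P$, and let $\sigma(P)$ be the signature of $X_P$.
Both are additive under fiber sums.
With $\chi_h=(\sigma+e)/4$, the \textit{slope} of $f=f_P$ is
\begin{equation}\label{slope}
\lambda_f=\frac{K_f^2}{\chi_f}=\frac{c_1^2(X_P)+8(g-1)}{\chi_h(X_P)+g-1}=\frac{12\sigma(P)+8n(P)}{\sigma(P)+n(P)}.
\end{equation}
Thus the slope determines the ratio $\sigma(P)/n(P)$.

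\subsection{Symplectic structures}
Let $f$ be a Lefschetz fibration of genus at least $2$.
An almost complex structure is \textit{adapted} to $f$ if it makes $f$ pseudoholomorphic and is standard in Lefschetz charts near the critical points.
A symplectic form is \textit{compatible} with $f$ if it tames an adapted structure.
For this it is enough that the form be positive on the fibers and tame the complex structure of the Lefschetz charts.

\begin{thm}[\cite{G2,G3}]\label{gompf}
Every adapted almost complex structure is tamed by a symplectic form, and all compatible symplectic forms are deformation equivalent.
\end{thm}

A K\"ahler form is compatible with a holomorphic fibration.
The usual symplectic forms on fiber sums, and on cyclic covers branched along fibers, are compatible as well.

\begin{thm}[\cite{Do}, {\cite[Theorem 3.10]{Sm}}]\label{donaldson}
After a deformation of the symplectic form and blow-ups, every closed symplectic $4$-manifold has a compatible Lefschetz fibration of genus at least $2$, without reducible fibers and with at least two disjoint $(-1)$-sections.
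\end{thm}

\subsection{Stable equivalence of positive relators}
The next proposition is a form of the stable classification of \cite{A2,EHKT} in which the stabilizing relator is arbitrary.
We include a proof, using the familiar device of localizing the factorization semigroup (cf.\ \cite{KK}).

\begin{prop}\label{stable}
Let $g\geq3$, and let $A,P,Q$ be irreducible positive relators in $\Gamma_g$ with $A$ surjective.
If $n(P)=n(Q)$ and $\sigma(P)=\sigma(Q)$, then $PA^k\sim QA^k$ for all large $k$.
\end{prop}
\begin{proof}
Let $M$ be the monoid with a generator $[c]$ for each nonseparating curve $c$, and with the relations $[a][b]=[t_a(b)][a]$.
Write $\bar u$ for the image in $\Gamma_g$ of $u\in M$.
Then $u[c]=[\bar u(c)]u$, so every positive relator is central in $M$.

Let $[c]$ be a letter of $A$.
Moving it to the front, we write $A=[c]A_c$.
Since $\bar A_c=t_c^{-1}$ fixes $c$, we also have $A=A_c[c]$.
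Hence $A^{t_c}=A_c^{t_c}[c]=[c]A_c=A$.
As $A$ is surjective, $A^\psi=A$ for all $\psi\in\Gamma_g$.
Consequently $A=[c]A_c=A_c[c]$ for \textit{every} nonseparating $c$ and a suitable $A_c$.

It follows that the monoid $\widehat M$ obtained by inverting the central element $A$ is a group.
Two elements $u,v\in M$ agree in $\widehat M$ if and only if $uA^k=vA^k$ for large $k$.
The kernel $Z$ of $\widehat M\to\Gamma_g$ is central, and it consists of the elements $BA^{-k}$ with $B$ a positive relator.
So $(n,\sigma)$ extends to a homomorphism $Z\to\Z^2$.
We must show that this homomorphism is injective.

The letters of the Humphries curves generate $\widehat M$, because they generate a subgroup which maps onto $\Gamma_g$ and hence contains every $[c]$.
Wajnryb's presentation of $\Gamma_g$ on these generators \cite{Wa} has the following relations:
commutation and braid relations, one chain relation, one lantern relation, and a relation saying that a certain word commutes with a certain conjugate of a generator.
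The commutation and braid relations hold in $\widehat M$.
So does the last relation, since a conjugate of a generator is a letter $[c]$, and $u$ commutes with $[c]$ whenever $\bar u(c)=c$.
Hence $Z$ is an abelian group generated by two elements.

Finally, the image of $Z$ in $\Z^2$ has rank two.
Indeed, there are irreducible relators with $(n,\sigma)$ equal to $(8g^2+4g,\,-4g^2-4g)$ and to $(8g^2+4g+1,\,-4g^2-4g-1)$ \cite[Section 4]{HKM}.
Therefore $Z\to\Z^2$ is injective.
\end{proof}

\begin{cor}\label{powers}
Let $P$ and $Q$ be irreducible surjective positive relators in $\Gamma_g$, $g\geq3$, with the same length and signature.
Then $P^j\sim Q^j$ for all large $j$.
\end{cor}
\begin{proof}
Taking $A=Q$, we get $k$ with $PQ^k\sim Q^{k+1}$.
Hence $P^iQ^k\sim Q^{i+k}$ for all $i$.
Taking $A=P$, we get $QP^i\sim P^{i+1}$ for large $i$, and hence $Q^kP^i\sim P^{i+k}$.
Positive relators commute in $M$, so $P^{i+k}\sim Q^{i+k}$.
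\end{proof}

\section{Lefschetz fibrations with a holomorphic multiple}
This section is devoted to Theorem~\ref{thmB}.
By Corollary~\ref{powers}, what we need is a supply of holomorphic fibrations with prescribed slope.
We obtain them from curves on a toric surface with a moving double point.

\begin{lem}\label{supply}
Let $g$ be sufficiently large.
Then every rational number $\lambda$ with $|\lambda-6|\leq1/8$ is the slope of a holomorphic genus-$g$ Lefschetz fibration over $\CP^1$ with projective total space, whose relator is irreducible and surjective.
\end{lem}
\begin{proof}
\textit{Step 1: the linear systems.}
Each of $0,1,\ldots,7$ is a sum of at most three numbers from $\{1,3\}$.
So we can write
\[
g+1=8(a-1)-\sum_{i=1}^q\binom{j_i}{2},\qquad 0\leq q\leq3,\quad j_i\in\{2,3\}.
\]
Let $S$ be the blow-up of $\CP^1\times\CP^1$ at $q$ of its four torus-fixed points, with exceptional curves $E_i$ and canonical class $K$.
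Put $L(a',b')=\OO(a',b')-\sum j_iE_i$.
Its polygon is a rectangle with $q$ corners cut off, so it is nef if $a',b'\geq6$ and very ample if $a',b'\geq7$.
Let $L=L(a,9)$.
The smooth curves in $|L|$ have genus $g+1$.

For $p\in S\setminus\bigcup E_i$, let $S_p$ be the blow-up of $S$ at $p$, with exceptional curve $E$.
Put
\[
L_p=L-2E=L(a-2,7)+2(\OO(1,1)-E).
\]
The system $|\OO(1,1)-E|$ has no base points, and together with $|L(a-2,7)|$ it embeds $S_p$.
Thus $L_p$ is very ample.
Its smooth curves have genus $g$, and $h^0(L_p)=h^0(L)-3$ does not depend on $p$.

Cr\'etois and Lang \cite[Theorem 1]{CL} proved the following for an ample line bundle on a smooth projective toric surface.
If the adjoint polygon is two-dimensional and the adjoint bundle has no root of order at least $2$, then the monodromy of the linear system is the whole mapping class group.
This applies when $p$ is a remaining torus-fixed point of $\CP^1\times\CP^1$, because the adjoint bundle of $L_p$ has degree $1$ on $E$.

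By Zariski's theorem, a Lefschetz pencil in $|L_p|$ then has surjective monodromy.
Its vanishing cycles all have the same topological type, since the discriminant is irreducible.
So they are nonseparating.
The pairs consisting of a point $p$ and a Lefschetz pencil in $|L_p|$ form a connected family.
Hence the same conclusions hold for every $p$.

\smallskip
\textit{Step 2: moving the double point.}
Let $r=[(a-7)/2]$, and let $\Theta\subset S$ be a smooth curve of class $\OO(r,1)$ disjoint from the $E_i$.
It is rational, and it meets the class $F=\OO(1,0)$ once.
Choose a map $\gamma:\CP^1\to\Theta$ of degree $k\geq0$.
Let $\mathcal W$ be the vector bundle over $\CP^1$ with fibers
\[
\mathcal W_t=H^0(S,L\otimes\mathfrak m_{\gamma(t)}^2)=H^0(S_{\gamma(t)},L_{\gamma(t)}).
\]

We claim that $\mathcal W(2k)$ is globally generated.
Let $u$ be an equation of $\Theta$.
Let $\xi_t$ be an equation of the member of $|F|$ through $\gamma(t)$; it has degree $k$ in $t$.
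The ideal $\mathfrak m_{\gamma(t)}=(\xi_t,u)$ is a complete intersection, so there is an exact sequence
\begin{multline*}
0\to\OO(L-2F-\Theta)\oplus\OO(L-F-2\Theta)\\
\to\OO(L-2F)\oplus\OO(L-F-\Theta)\oplus\OO(L-2\Theta)\to L\otimes\mathfrak m_{\gamma(t)}^2\to0.
\end{multline*}
The two bundles on the left are $L(a-2-r,8)$ and $L(a-1-2r,7)$.
They are nef on a toric surface, so their $H^1$ vanishes.
Hence every element of $\mathcal W_t$ has the form $\xi_t^2A_1+\xi_tuA_2+u^2A_3$ with the $A_i$ sections on $S$.
This proves the claim.

Now let $d>2k$, and let $s$ be a general section of $\mathcal W(d)$.
By global generation, $s$ meets the discriminant transversely and only at curves with a single node.
It therefore defines a holomorphic Lefschetz fibration $f:Y\to\CP^1$ without reducible fibers.
Here $Y$ lies in the blow-up $T$ of $\CP^1\times S$ along the graph $\Lambda$ of $\gamma$.

To find the monodromy, choose sections $s'$ of $\mathcal W(d-1)$ and $s''$ of $\mathcal W(d)$ whose values at $t=0$ span a Lefschetz pencil, with $s'(0)$ smooth.
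After the substitution $t=\epsilon\tau$ and division by $\epsilon$, the section $ts'+\epsilon s''$ converges to $\tau s'(0)+s''(0)$ on compact sets as $\epsilon\to0$.
For small $\epsilon$, its monodromy over a suitable disk is therefore surjective.
This persists for nearby sections, so we may assume that $f$ has surjective monodromy.

\smallskip
\textit{Step 3: the slope.}
Let $H$ be the class of a fiber of $T\to\CP^1$, and let $\mathcal E\subset T$ be the exceptional divisor.
Then $Y$ has class $L+dH-2\mathcal E$.
Its relative canonical class is the restriction of $K+L+dH-\mathcal E$.
Thus $f_*\omega_f$ is the kernel of the surjection from $H^0(K+L)\otimes\OO(d)$ to $\gamma^*(K+L)\otimes\OO(d)$, and
\[
\chi_f=\deg f_*\omega_f=dg-k\,(K+L)\cdot\Theta .
\]
For classes $D,D'$ pulled back from $\CP^1\times S$, we have $\mathcal E\cdot D\cdot D'=0$ and $\mathcal E^2\cdot D=-D\cdot\Lambda$.
Moreover $\mathcal E^3=-\deg\gamma^*TS=k\,K\cdot\Theta$.
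Hence
\begin{align*}
K_f^2&=(K+L+dH-\mathcal E)^2\cdot(L+dH-2\mathcal E)\\
&=d\{(K+L)^2+2(K+L)\cdot L-5\}-k\,(5L+6K)\cdot\Theta .
\end{align*}
Up to bounded errors, we have
\[
g=8a,\quad (K+L)^2=14a,\quad (K+L)\cdot L=16a,\quad L\cdot\Theta=\tfrac{11}{2}a,\quad K\cdot\Theta=-a.
\]
So $\lambda_f$ is a fractional linear function of $\theta=k/d$ with rational coefficients.
As $g\to\infty$, this function converges uniformly on $[0,1/2]$ to
\[
\frac{92-43\theta}{16-9\theta}.
\]
The limit equals $23/4<47/8$ at $\theta=0$ and $141/23>49/8$ at $\theta=1/2$.
Since $\theta$ can be any rational number in $[0,1/2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
(a) Let $P$ be a relator of $f$.
Let $Q$ be a relator of a fibration from Lemma~\ref{supply} with the same slope.
By (\ref{slope}), the relators $P^{n(Q)}$ and $Q^{n(P)}$ have the same length and signature.
Corollary~\ref{powers} gives $P^{jn(Q)}\sim Q^{jn(P)}$ for all large $j$.
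The right-hand side is the relator of a holomorphic fibration with projective total space.

(b) Choose $\psi_0,\ldots,\psi_{2g}\in\Gamma_g$ which take one vanishing cycle of $P$ to each of the Humphries curves.
Then $P^{\psi_0}\cdots P^{\psi_{2g}}$ is surjective and has the same slope as $P$.
Now apply (a).
\end{proof}

\section{Lefschetz fibrations with a projective branched cover}
In this section we establish Theorem~\ref{thmA} and Corollary~\ref{corC}.
We begin with a lemma on plane curves, and then transplant these curves into $X$.

\subsection{Plane curves with one double point}
From now on, $S$ is the blow-up of $\CP^2$ at the origin of $\C^2$.
Let $E$ be the exceptional curve and $\ell$ the line at infinity.
Put $L=d\ell-2E$ with $d\geq8$; this class is very ample.

For a smooth curve $C\in|L|$ transverse to $\ell$, let $C^\circ$ be the complement of small disks around the $d$ points of $C\cap\ell$.
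A \textit{vanishing cycle of $C^\circ$} is a curve which is contracted to a node at the end of some path of smooth curves in $|L|$, the whole path being transverse to $\ell$.

\begin{lem}\label{sheet}
The twists along the vanishing cycles of $C^\circ$ generate $\Gamma(C^\circ)$.
\end{lem}
\begin{proof}
For $3\leq a\leq d$ and $5\leq b\leq d$, consider the family $V_{a,b}$ of polynomials
\[
y^b-x^a+\sum c_{ij}x^iy^j,\qquad i+j\geq2,\quad \frac ia+\frac jb<1 .
\]
Each of them defines a curve in the blow-up of $\C^2$, namely its total transform minus $2E$.
The smooth curves, cut off by a large ball, are all diffeomorphic to one surface $M_{a,b}$, and $M_{d,d}=C^\circ$.
We show by induction that the twists along the vanishing cycles of $V_{a,b}$ generate $\Gamma(M_{a,b})$.

Let $(a,b)=(3,5)$.
In the chart $x=uv$, $y=u$, the polynomial $y^5-x^3$ gives the curve $u(u^2-v^3)=0$.
It has an $E_7$ singularity whose smooth branch is $E$.
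Hence $M_{3,5}$ is the $E_7$ Milnor fiber with the boundary circle of the smooth branch capped off.
It has genus $3$ and one boundary component.

The Milnor fiber is a regular neighborhood of seven vanishing cycles which intersect according to the Dynkin diagram \cite{AC}.
The Humphries generators for a genus-$3$ surface with one boundary component have the same intersection pattern.
So the seven twists generate the mapping class group after a suitable one of the two boundary circles is capped.

To see which one, consider the residue of $du\wedge dv$ on the curve $u(u^2-v^3)=1$.
It vanishes to order $1$ at the end belonging to the smooth branch, to order $3$ at the other end, and nowhere else.
The vanishing cycles have winding number zero with respect to it.
If the second end is capped, winding numbers remain defined modulo $3$ and are preserved by the seven twists, which therefore cannot generate.
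So the suitable circle is the first one, and the case $(3,5)$ follows.

Next we pass from $(a,b)$ to $(a+1,b)$.
Take the member
\[
y^b=x^2(x-x_1)\cdots(x-x_{a-1}),\qquad 0<x_1<\cdots<x_{a-1},
\]
of $V_{a+1,b}$, and perturb it slightly so that it becomes smooth over $x=0$.
The part lying over a disk which contains $0,x_1,\ldots,x_{a-2}$ but not $x_{a-1}$ is a copy of $M_{a,b}$.
Letting $x_{a-1}$ tend to infinity, we see that the vanishing cycles of $V_{a,b}$ are vanishing cycles of $V_{a+1,b}$.
So this part is full for the group in question.

The surface $M_{a+1,b}$ is the union of this part and a neighborhood of the $b$ lifts of the segment $[x_{a-2},x_{a-1}]$.
Shrinking the segment to a point creates an $A_{b-1}$ singularity.
Its vanishing cycles $u_1,\ldots,u_{b-1}$ are the unions of two consecutive lifts.
The curve $u_i$ meets $M_{a,b}\cup\nu(u_1)\cup\cdots\cup\nu(u_{i-1})$ in a single arc.
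This arc is nonseparating, because the part of the curve over a disk containing only $0,x_1,\ldots,x_{a-3}$ is connected.
Lemma~\ref{band} now completes the step.
The step from $(a,b)$ to $(a,b+1)$ is the same, with $x$ and $y$ exchanged.
\end{proof}

\subsection{A pencil of large degree}\label{pencil}
Let $X$ be any closed symplectic $4$-manifold.
Let $f_0:X_0\to S^2$ be a fibration given by Theorem~\ref{donaldson}, with fiber $\Sigma$ and with $m\geq2$ disjoint $(-1)$-sections.
Remove tubular neighborhoods $N_1,\ldots,N_m$ of the sections.
What remains has a fiber $\Sigma^\circ$ with $m$ boundary circles, and vanishing cycles $v_1,\ldots,v_n\subset\Sigma^\circ$.

By the Riemann existence theorem, we can identify $\Sigma^\circ$ with the set $\{|h|\leq1\}$ for a meromorphic function $h$ of degree $m$ on $\Sigma$, for some complex structure.
We choose $h$ to be simply branched, with all its branch values in the open unit disk.
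Join the branch values to the unit circle by disjoint paths.
Over each path lies one arc through a critical point of $h$, which we call a \textit{thimble}.
Each thimble joins two different boundary circles, and the thimbles cut $\Sigma^\circ$ into disks.
None of these data depends on $d$.

Choose a general pencil $\phi:S\dashrightarrow\CP^1$ in $|L|$.
It is a Lefschetz pencil whose base points and nodes lie off $\ell$, and $\rho=\phi|_\ell$ is a simple branched cover of degree $d$.
Take a small closed disk $D\subset\ell$ on which $\rho$ is injective, such that $\rho(D)$ contains no critical value of $\rho$ or $\phi$.
Identify the base of $f_0$ with $\ell$ so that the critical values of $f_0$ lie inside a smaller closed disk $D'\subset\operatorname{int}D$.
Put $\Delta=\ell\setminus D'$.

The surface $S\setminus E$ is the total space of $\OO(1)$ over $\ell$.
We write $z$ for the fiber coordinate, using a holomorphic trivialization over $\Delta$ and a Hermitian norm for which this trivialization is unitary.
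Since the sections and $E$ have the same self-intersection, there is a smooth map $(f_0,z):X_0\to S$ with the following properties.
\begin{enumerate}
\item[(i)] It maps each $N_s$ diffeomorphically onto $\{|z|\geq1\}\cup E$, preserving orientation, and it maps the rest of $X_0$ into $\{|z|\leq1\}$.
\item[(ii)] Over $\Delta$ we have $X_0=\Delta\times\Sigma$ and $z=h$.
\item[(iii)] Near the critical points of $f_0$ we have $z=0$.
\end{enumerate}
Indeed, the prescriptions over $\Delta$ and on the $N_s$ can be matched because $\Delta$ is a disk, and then $z$ can be extended by a partition of unity.
For small $\epsilon>0$, we define
\[
\Phi=\phi\circ(f_0,\epsilon z).
\]

Choose an almost complex structure $J$ adapted to $f_0$ which makes $(f_0,z)$ holomorphic on the $N_s$ and over $\ell\setminus D$.
Let $\eta$ be a symplectic form taming $J$.
By Theorem~\ref{gompf}, it is deformation equivalent to the given form on $X_0$.
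The map $\Phi$ is $J$-holomorphic on the $N_s$ and over $\ell\setminus D$.
On the rest of $X_0$ it is $C^1$-close to $\rho\circ f_0$, and it equals $\rho\circ f_0$ near the critical points of $f_0$.
Hence the fibers of $\Phi$ are $\eta$-symplectic, and its critical points are of three kinds:
\begin{enumerate}
\item[(I)] the copies in each $N_s$ of the critical points of $\phi$;
\item[(II)] one point for each pair consisting of a critical point of $\rho$ and a critical point of $h$;
\item[(III)] the critical points of $f_0$.
\end{enumerate}
Near a critical point of $\rho$, the Morse lemma with parameter $z$ gives $\phi=\zeta^2+\kappa(z)$ with $\kappa'(0)\neq0$.
There we have
\begin{equation}\label{local}
\Phi=\zeta^2+\kappa(\epsilon h),
\end{equation}
so the points of kind (II) are nondegenerate.

Thus $\Phi$ is a symplectic Lefschetz pencil with $m(d^2-4)$ base points.
We blow these up and perturb the map slightly to separate the critical values.
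The result is a Lefschetz fibration $f:\widetilde X\to S^2$ with $(-1)$-sections, compatible with the blown-up form.
Let $g$ be its genus and $G\subset\Gamma_g$ its monodromy group.

We now describe the fiber.
Let $\Omega$ be the set of values $c$ such that $C=\phi^{-1}(c)$ is smooth and meets $\{|z|\leq\epsilon\}$ in $d$ disks, which lie over $\Delta$ and are graphs over the $z$-coordinate.
This set is the complement of finitely many points and small disks.
For $c\in\Omega$, the fiber of $\Phi$ decomposes as
\[
\Sigma_1\cup\cdots\cup\Sigma_d\cup C_1\cup\cdots\cup C_m .
\]
Each \textit{copy} $\Sigma_j$ is identified with $\Sigma^\circ$ by (ii), and each \textit{sheet} $C_s\subset N_s$ is identified with $C^\circ$.
The $s$-th boundary circle of $\Sigma_j$ is glued to the $j$-th boundary circle of $C_s$.

Transport along a loop in $\Omega$ preserves each sheet.
It permutes the copies, respecting their identifications with $\Sigma^\circ$.
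Every permutation occurs, since $\rho$ is a simple branched cover.
For a curve or an arc $\alpha\subset\Sigma^\circ$, we write $\alpha_j$ for its image in $\Sigma_j$.

\begin{lem}\label{cycles}
The group $G$ contains the twists along the following curves.
\begin{enumerate}
\item[(I)] Every vanishing cycle of $C^\circ$, in every sheet. Hence the sheets are full.
\item[(II)] For every thimble $\alpha$ and all $j\neq k$, a curve made of $\alpha_j$, $\alpha_k$ and two arcs, one in each of the two sheets which $\alpha$ joins.
\item[(III)] The curves $(v_i)_j$, for all $i$ and $j$.
\end{enumerate}
Moreover, $f$ has no reducible fibers.
As $d\to\infty$, we have $g\to\infty$ and $\lambda_f\to6$.
\end{lem}
\begin{proof}
By Zariski's theorem, $\pi_1(\Omega)$ maps onto the fundamental group of the space of smooth curves in $|L|$ transverse to $\ell$.
The discriminant of $|L|$ is irreducible.
So every vanishing cycle of $C^\circ$ is obtained from a vanishing cycle of $\phi$ by transport in $\Omega$.
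This gives the first part of (I), and Lemma~\ref{sheet} gives the second.

In the model (\ref{local}), the fiber over $\kappa(\epsilon z_0)$ with $|z_0|>1$ is a double cover of a domain in $\Sigma$, branched at the points $h^{-1}(z_0)$.
Over $\Sigma^\circ$ this cover consists of two of the copies.
The vanishing cycles are the preimages of the thimbles, prolonged to the branch points.
This gives (II) for one pair $j,k$.
The critical values in $\rho(D)$ give (III) for one $j$.
Transport in $\Omega$ gives the remaining cases.

Each vanishing cycle is nonseparating.
For kind (I), this holds because the vanishing cycles of $|L|$ all have the same topological type in $C$, and they generate $\Gamma(C^\circ)$.
For kind (II), the curve crosses a boundary circle of a sheet exactly once.
For kind (III), it holds by the choice of $f_0$.

The decomposition of the fiber gives $2g=md^2+O(d)$.
We also have $c_1^2(\widetilde X)=c_1^2(X_0)-m(d^2-4)$ and $\chi_h(\widetilde X)=\chi_h(X_0)$.
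Hence $\lambda_f\to6$ by (\ref{slope}).
\end{proof}

We call the curves in (II) \textit{exchange curves}.
The arc of an exchange curve in a sheet joins two different boundary circles, so it is nonseparating in that sheet.

\subsection{Surjectivity of the monodromy}

\begin{lem}\label{onto}
If $X$ is simply connected and $d$ is sufficiently large, then $G=\Gamma_g$.
\end{lem}
\begin{proof}
\textit{Step 1: a connected full subsurface.}
Choose $m-1$ thimbles which connect the boundary circles of $\Sigma^\circ$ in the pattern of a tree.
Call them \textit{tree arcs}.
Let $R$ be the union of the sheets and of bands along $\alpha_1$ and $\alpha_2$, for all tree arcs $\alpha$.
Add the sheets one at a time, applying Lemma~\ref{join} to the exchange curves of the tree arcs.
This shows that $R$ is full.
Its genus is at least $\binom{d-1}{2}-1>d$.

\smallskip
\textit{Step 2: good words.}
A \textit{word} is a cyclic sequence of oriented arcs in $\Sigma^\circ$, placed in pairwise different copies $\Sigma_j$ with $j\geq3$.
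A \textit{carrier} of a word is a simple closed curve obtained by joining these arcs, in the given order, with a nonseparating system of arcs in $R$.
A carrier of the empty word is a nonseparating curve in $R$.
Carriers exist by (C2), and any two differ by an element of $\Gamma(R)$ by (C1).

Call a word \textit{good} if the twists along its carriers lie in $G$.
This property is unchanged by inverting the word or by isotopies of its arcs.
The empty word is good.
We use the following rule.
\begin{quote}
$(*)$ Let $u$ and $v$ be words which occupy disjoint sets of copies. If two of the words $u$, $v$, $uv$ are good, then so is the third.
\end{quote}
To prove it, draw a cross in a small disk in $R$.
Apply (C2) to the complement of the disk to extend the cross to carriers $a$ of $u$ and $b$ of $v$, which meet only at the cross and for which $R\setminus(a\cup b)$ is connected.
The oriented resolution $c$ of $a\cup b$ is a carrier of $uv$.
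We have $c=t_a^{\pm1}(b)=t_b^{\mp1}(a)$.
Hence any two of $t_a,t_b,t_c$ generate a group containing the third, which proves $(*)$.

Since words are cyclic, $(*)$ allows us to insert or delete a good word at any position.

\smallskip
\textit{Step 3: triangles.}
Call an arc $\alpha\subset\Sigma^\circ$ \textit{movable} if $\alpha_j\alpha_k^{-1}$ is good for all distinct $j,k\geq3$.
Thimbles are movable, because the exchange curves are carriers of these words.

Suppose that disjoint arcs $\alpha,\beta,\gamma$ and three boundary segments bound a hexagon in $\Sigma^\circ$, oriented so that $\gamma$ is homotopic to $\alpha$ followed by $\beta$.
We call this a \textit{triangle}.
We claim that if $\alpha$ and $\beta$ are movable, then $\gamma_j\beta_l^{-1}\alpha_k^{-1}$ is good for all distinct $j,k,l\geq3$, and $\gamma$ is movable.

Let $I\subset\partial\Sigma_j$ be the side of the hexagon between the end of $\alpha_j$ and the beginning of $\beta_j$.
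Choose carriers $a$ of $\alpha_j\alpha_k^{-1}$ and $b$ of $\beta_j\beta_l^{-1}$ which cross once, just inside $R$, and cut off a small triangular region with side $I$.
By (C2), we can arrange that they are otherwise disjoint and do not separate the rest of $R$.
The oriented resolution of $a\cup b$ runs along $\alpha_j$, then parallel to $I$, and then along $\beta_j$.
It is therefore isotopic to a carrier of $\gamma_j\beta_l^{-1}\alpha_k^{-1}$.
As it equals $t_a^{\pm1}(b)$, this word is good.

Combining two such words by $(*)$, we find that
\[
\gamma_j\gamma_{j'}^{-1}\,\alpha_{k'}\beta_{l'}\beta_l^{-1}\alpha_k^{-1}
\]
is good.
Deleting $\beta_{l'}\beta_l^{-1}$ and then $\alpha_{k'}\alpha_k^{-1}$ shows that $\gamma$ is movable.
This proves the claim.

\smallskip
\textit{Step 4: a presentation of the trivial group.}
For each vanishing cycle $v_i$ of $f_0$, choose an arc $\beta^i\subset\Sigma^\circ$ which meets $v_i$ once.
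Regard the boundary circles of $\Sigma^\circ$ as punctures.
Any two ideal triangulations are related by flips \cite{Ha}.
So there is a finite sequence of triangulations, each differing from the previous one by a flip, such that the first contains the thimbles up to isotopy and each of the arcs $\beta^i$ and $t_{v_i}(\beta^i)$ occurs in some member.
Let $\mathcal A$ be the set of all their edges.

The first triangulation is obtained from the thimbles by cutting triangles off polygons one at a time.
The new edge of a flip forms a triangle with two old edges.
By Step 3, every arc in $\mathcal A$ is therefore movable.
(If two sides of a triangle are the same edge, we use parallel copies of it.)

It follows that each of the words below is good, in whichever distinct copies $j\geq3$ its letters are placed.
\begin{enumerate}
\item[(1)] The words $\alpha\alpha^{-1}$ for $\alpha\in\mathcal A$, and the boundary words of all the triangles. These are good by Step 3.
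\item[(2)] The one-letter words $\alpha$, where $\alpha$ is a tree arc. Indeed, the exchange curve through $\alpha_j$ and $\alpha_1$ meets $R$ in a single arc. This arc is nonseparating because $R$ also contains the band along $\alpha_2$.
\item[(3)] The words $t_{v_i}(\beta^i)\,(\beta^i)^{-1}$. A carrier is obtained by applying the twist along $(v_i)_j$, which lies in $G$, to a carrier of $\beta^i_j(\beta^i_k)^{-1}$.
\end{enumerate}

The generators $\mathcal A$ and the relators (1) present the fundamental group of the space obtained from $\Sigma^\circ$ by collapsing its whole boundary to one point.
Adding the relators (2) gives $\pi_1(\Sigma)$.
Each relator (3) is a conjugate of $v_i^{\pm1}$.
So the relators (1), (2) and (3) together present $\pi_1(X_0)=\pi_1(X)=1$.

Hence every thimble, viewed as a one-letter word, can be obtained from the empty word by finitely many insertions and deletions of these relators and their inverses.
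Fix such a derivation for each thimble.
The presentation and the derivations do not depend on $d$.
We may thus assume that $d-2$ exceeds the lengths of all the words which occur in them.
Then every inserted relator can be placed in unoccupied copies.
By $(*)$, the word $\alpha_j$ is good for every thimble $\alpha$ and every $j\geq3$.

\smallskip
\textit{Step 5: conclusion.}
Using the carriers of these one-letter words and Lemma~\ref{band}, we attach to $R$, one at a time, bands along all the $\alpha_j$ with $j\geq3$.
The subsurface remains full.

Now let $\alpha$ be a thimble other than a tree arc, and let $j\in\{1,2\}$.
The exchange curve through $\alpha_j$ and $\alpha_3$ meets the present subsurface in a single arc.
This arc is nonseparating, since the sheets stay connected through the bands of $R$.
So we can attach the bands along these $\alpha_j$ as well.

The result is a full subsurface whose complement is a union of disks.
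Therefore $G=\Gamma_g$.
\end{proof}

We can now finish the proofs.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $f:\widetilde X\to S^2$ be the fibration of Section~\ref{pencil}, with $d$ large.
By Lemmas~\ref{cycles} and~\ref{onto}, it satisfies the hypotheses of Theorem~\ref{thmB}(a).
Hence, for infinitely many $N$, the fibration induced on $Y_N$ is isomorphic to a holomorphic fibration on a projective surface.
The symplectic form induced from $\widetilde X$ and a K\"ahler form are both compatible with this fibration.
By Theorem~\ref{gompf}, they are deformation equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The construction of Section~\ref{pencil} and Lemma~\ref{cycles} make no use of the fundamental group.
Apply Theorem~\ref{thmB}(b) to $f$, and then Theorem~\ref{gompf}.
\end{proof}

\begin{rem}
If $\pi_1(X)$ is finite, Theorem~\ref{thmA} applies to the universal cover of $X$.
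So a blow-up of $X$ again has a finite symplectic branched cover which is deformation equivalent to a projective surface.
To obtain it, we blow up all the preimages of the chosen points, which amounts to a further blow-up of $\widetilde X$ at points off the branch locus.
\end{rem}

\end{document}
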